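\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\m}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\delbar}{\bar\partial}
\newcommand{\git}{/\!\!/}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

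\title{The moduli space of polystable holomorphic submersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that polystable holomorphic submersions over a fixed projective base form a Hausdorff complex space, with no restriction on their relative automorphism groups. The fibres are assumed to degenerate to cscK manifolds whose automorphism groups have constant dimension. Every submersion with an optimal symplectic connection defines a point of this space, which extends Ortu's moduli space of submersions with discrete automorphisms. We also prove that a polystable submersion with cscK fibres admits an optimal symplectic connection, as conjectured by Dervan and Sektnan. The locus of such submersions carries a Weil-Petersson type K\"ahler metric, and every relatively compact open subset of the moduli space is K\"ahler.
\end{abstract}

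\maketitle
\tableofcontents

\section{Introduction}

By the Hitchin-Kobayashi correspondence \cite{Don85,UY}, the vector bundles which admit a Hermite-Einstein metric are the polystable ones. Stable bundles are the easiest to parametrise, since stability is an open condition. A strictly polystable bundle has extra automorphisms and, in general, small deformations which are not polystable, so near such a point the moduli space is a quotient in the sense of geometric invariant theory (GIT) \cite{BS}. The same distinction appears for manifolds with a constant scalar curvature K\"ahler (cscK) metric. Their moduli space is due to Fujiki and Schumacher \cite{FS} when the automorphisms are discrete, and to Dervan and Naumann \cite{DN} in general; see also Inoue \cite{Ino}. In this paper we make the corresponding step for holomorphic submersions.

Fix a connected projective manifold $B$, an ample line bundle $L$ and a K\"ahler metric $\omega_B\in c_1(L)$. By a \emph{submersion} we mean a proper holomorphic submersion $\pi_Y:(Y,H)\to B$ with connected fibres and a relatively ample line bundle, taken up to pull-backs from $B$. We write $\Aut(\pi_Y)$ for its group of automorphisms over $B$. We call $Y$ \emph{admissible} if each fibre $Y_b$ degenerates to a cscK manifold $X_b$, and the dimension $d$ of $\Aut(X_b,H_b)$ does not depend on $b$. The number $d$ and the Hilbert polynomial of the fibres are fixed throughout.

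Optimal symplectic connections were defined by Dervan and Sektnan \cite{DS1} on admissible submersions $X$ with cscK fibres. Ortu \cite{Or1} extended the definition to submersions $Y$ which degenerate to such an $X$. Her equation, for a relatively cscK metric $\omega$ on $X$, is
\begin{equation}\label{Eq:OSCintro}
p_E(\Theta(\omega))+\frac{\lambda}{2}\nu(v)=0 .
\end{equation}
Here $\Theta$ is a curvature term, $p_E$ is the projection onto fibrewise holomorphy potentials, $v$ is the fibrewise Kodaira-Spencer class of the degeneration, $\nu$ is a quadratic moment map and $\lambda>0$. The equation of Dervan and Sektnan is the case $v=0$. Ortu conjectured that the submersions with an optimal symplectic connection have a Hausdorff complex moduli space \cite[\S1]{Or1}, and she constructed one for those with discrete relative automorphism group \cite[Theorem 1.1]{Or2}. In the presence of automorphisms, she later showed that stable small deformations of a solution again admit a solution \cite[Theorem 1.1]{Or3}.

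We remove the assumption on the automorphisms. Polystability is defined in \S\ref{Subsec:fibrations}; it is the condition of Dervan and Sektnan \cite{DS2}, tested only on degenerations which remain admissible outside codimension two in $B$. We say that $Y$ is \emph{analytically semistable} if it is the general member of a $\bb C^*$-equivariant family of admissible submersions over $\bb C$ whose central member is polystable.

\begin{theorem}\label{Thm:moduli}
There is a Hausdorff complex space $\m M$ whose points are the isomorphism classes of all polystable admissible submersions over $B$. It has the following properties.
\begin{enumerate}
\item If $Y$ is polystable, then $\Aut(\pi_Y)$ is reductive and a neighbourhood of $[Y]$ is isomorphic to $W_Y\git\Aut(\pi_Y)$, where $W_Y$ is the base of the versal family of admissible deformations of $Y$. The polystable members of this family are those with closed orbit.
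\item An analytically semistable submersion has a unique polystable degeneration. Analytic semistability is open in families of admissible submersions, and a family of analytically semistable submersions induces a holomorphic map to $\m M$.
\end{enumerate}
\end{theorem}

The next result relates $\m M$ to equation \eqref{Eq:OSCintro}. Let $\f a(X,v)\subseteq\Lie\Aut(\pi_X)$ be the annihilator of $v$. This is the complexified kernel of the linearised equation.

\begin{theorem}\label{Thm:OSC}
\begin{enumerate}
\item An admissible submersion with cscK fibres admits an optimal symplectic connection in the sense of Dervan and Sektnan if and only if it is polystable.
\item Let $\{Y_s\}$ be a family of admissible submersions over a disc, such that $Y_0=X$ has cscK fibres and \eqref{Eq:OSCintro} has a solution. Then $Y_s$ is analytically semistable for small $s\neq0$, and it is polystable if $\dim\Aut(\pi_{Y_s})\geq\dim\f a(X,v)$. In particular, every submersion with an optimal symplectic connection in the sense of Ortu defines a point of $\m M$.
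\item If all fibres of $Y$ degenerate to the same cscK manifold, then a slice at that manifold associates a pair $(X,v)$ to $Y$, and $Y$ is polystable if and only if \eqref{Eq:OSCintro} has a solution for this pair.
\end{enumerate}
\end{theorem}

The construction of \cite{Or2} rests on the invertibility of the linearised equation, that is, on $\f a(X,v)=0$. In that case $Y$ is polystable by (ii), and our chart is the quotient of $W_Y$ by a finite group, as in \cite{Or2}. In general a submersion must be identified with its polystable degeneration (Remark \ref{Rmk:example}). With this identification, the two theorems provide a moduli space for all submersions with an optimal symplectic connection.

Dervan and Sektnan conjectured that optimal symplectic connections exist exactly on polystable fibrations \cite[Conjecture 1.3]{DS2}. Existence is known to imply semistability \cite{DS2} and a form of polystability \cite{Hal}. In the other direction, besides \cite{Or3}, McCarthy \cite{McC} reduced the equation on an isotrivial fibration to the Hermite-Yang-Mills equation on a principal bundle. We obtain the existence half of the conjecture.

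\begin{corollary}\label{Cor:DS}
An admissible submersion with cscK fibres which is polystable in the sense of Dervan and Sektnan admits an optimal symplectic connection.
\end{corollary}

Our last result concerns K\"ahler metrics. We write $f_Y$ for the moduli map $b\mapsto[X_b]$.

\begin{theorem}\label{Thm:WP}
\begin{enumerate}
\item The submersions with cscK fibres form a closed analytic subspace $\m M^0\subseteq\m M$, which carries a Weil-Petersson type K\"ahler metric.
\item Each fibre of the map $[Y]\mapsto f_Y$ has a K\"ahler neighbourhood in $\m M$.
\item Every relatively compact open subset of $\m M$ is K\"ahler.
\end{enumerate}
\end{theorem}

We now describe the construction. A submersion is a principal bundle on $B$ together with an equivariant map to a Hilbert scheme, which suggests the theory of vortices \cite{Ban,Mun,LT} and of gauged maps \cite{GSW}. That theory does not apply directly, because the invariant of Dervan and Sektnan comes from a quadratic form on the Lie algebra of the structure group which need not be positive. The form is, however, positive on the automorphisms of a cscK manifold. Our main step is to reduce the structure group to the normaliser of these automorphisms. The reduction is only smooth along $B$, but it depends holomorphically and functorially on $Y$. It turns $Y$ into a possibly non-integrable connection and a section of a vector bundle, and the vortex equation for this pair is solvable exactly when $Y$ is polystable (Theorem \ref{Thm:HK}). This equation takes the place of \eqref{Eq:OSCintro}, and it does not require the manifolds $X_b$ to form a holomorphic family. The existence proof follows Uhlenbeck-Yau \cite{UY} and Simpson \cite{Sim}, and the gluing of local GIT quotients follows the pattern of \cite{DN,Ino,BS,Fan}.

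Some questions remain open. The metric in Theorem \ref{Thm:WP}(iii) involves a large parameter, and we do not prove that one value works on a whole non-compact component of $\m M$. So, outside the cases (i) and (ii), we do not recover the global metric stated in \cite{Or2} for discrete automorphisms. We do not claim that every point of $\m M$ arises from a solution of \eqref{Eq:OSCintro}. Finally, we do not prove that a solution implies polystability with respect to all the singular degenerations allowed in \cite{DS2}.

\subsection*{Outline}
Section \ref{Sec:preliminaries} contains a slice theorem for degenerations to cscK manifolds, the definition of polystability and a formula for $p_E(\Theta)$. In Section \ref{Sec:construction} we introduce and solve the vortex equation, and we prove Theorems \ref{Thm:moduli} and \ref{Thm:OSC}. Theorem \ref{Thm:WP} is proved in Section \ref{Sec:WP}.

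\section{Preliminaries}\label{Sec:preliminaries}

All complex spaces are reduced, and integrals over $B$ use the volume form of $\omega_B$. We use freely the basic theory of reductive group actions on affine varieties and Stein spaces, including Luna's slice theorem \cite{Lun,Sno}. Three facts will recur. Every point is carried by a one-parameter subgroup to the closed orbit in its orbit closure. An invariant neighbourhood of a closed orbit contains one which is saturated for the quotient map. A closed orbit in a representation is an equivariant holomorphic retract of an invariant neighbourhood.

If $u$ is a Hermitian endomorphism, the \emph{weights} of a vector are the eigenvalues of $u$ for which it has a non-zero component.

\subsection{Deformation theory of cscK manifolds}\label{Subsec:cscK}
Consider polarised manifolds $(M,H)$ of dimension $m$ with Hilbert polynomial $\chi_r=\chi(M,H^r)$. By Matsusaka's theorem there is an $r_0$ such that $H^r$ is very ample and has no higher cohomology for $r\geq r_0$. Put
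\[
I=\{r_0,\dots,r_0+2m+2\},\qquad \Gamma=\prod_{r\in I}\mathrm{PGL}(\chi_r),\qquad \f s=\Lie\Gamma,
\]
and let $U\subset\Gamma$ be the standard maximal compact subgroup. The manifolds $(M,H)$, together with a basis up to scale of each $H^0(M,H^r)$ for $r\in I$, are parametrised by a locally closed subscheme $Z$ of the Hilbert scheme of a product of projective spaces. The $\Gamma$-orbits are the isomorphism classes, and the stabiliser $\Gamma_z$ is $\Aut(M_z,H_z)$. Its identity component is denoted by $\Gamma_z^0$.

Let $Z^0\subseteq Z$ be the set of cscK manifolds with $\dim\Gamma_z=d$, and let $Z^+$ be the set of points whose orbit closure meets $Z^0$. We need the following results.

\begin{theorem}\label{Thm:known}
Let $(\omega,J)$ be a cscK structure on $(M,H)$.
\begin{enumerate}
\item The group $\Aut(M,H)$ is the complexification of its subgroup of isometries (Matsushima, Lichnerowicz), and its identity component is transitive on the cscK metrics in the class \cite{BB}.
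\item Let $\m U$ be a $C^k$-neighbourhood of $J$, with $k$ large. The Calabi flow starting at an $\omega$-compatible integrable structure sufficiently close to $J$ exists for all time. Modulo Hamiltonian diffeomorphisms, it stays in $\m U$ and converges to a cscK structure \cite[\S5]{CS}.
\end{enumerate}
Moreover, in any K\"ahler class the Calabi flow does not increase the Mabuchi distance \cite{CC}, and the distance between the potentials $0$ and $\varphi$ controls $\int|\varphi|(\omega^m+\omega_\varphi^m)$ \cite{Dar}.
\end{theorem}

Call $z\in Z$ \emph{normalised} if its bases are $L^2$-orthonormal for a cscK metric. By (i),
\begin{equation}\label{Eq:normalised}
z\text{ and }\gamma z\text{ are normalised}\quad\Longrightarrow\quad\gamma\in U\,\Gamma_z^0 .
\end{equation}
The next lemma is a version of the argument by which Chen and Sun prove the uniqueness of cscK degenerations.

\begin{lemma}\label{Lemma:flow}
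Let $z$ be normalised and let $\m N$ be a compact $U$-invariant neighbourhood of $Uz$. For $z'$ close to $Uz$ there is a continuous path $\gamma:[0,\infty)\to\Gamma$ with $\gamma(0)=1$, such that $\gamma(t)z'$ stays in $\m N$ and all its limit points are normalised. If $z_1'$ and $z_2'=gz_1'$ are close to possibly different normalised points, their paths can be chosen so that $\gamma_2(t)g\gamma_1(t)^{-1}$ is bounded in $\Gamma$.
\end{lemma}

\begin{proof}
By Moser's argument we can realise $(M_{z'},H_{z'})$ as a complex structure close to that of $M_z$, for the same symplectic form and the same Hermitian line bundle with connection. Run the Calabi flow. After a short initial segment, let $\gamma(t)$ be a continuous change of basis to orthonormal bases for the evolving metric. Since $h^0(H^r)$ is constant, the sets of orthonormal bases vary continuously with the complex structure. The first claim thus follows from Theorem \ref{Thm:known}(ii).

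For the second, we have two flows $\omega_t$ and $\omega_t'=\omega_t+i\partial\delbar\varphi_t$ on the same polarised manifold. Their distance is bounded, so $\varphi_t$ is bounded in $L^1$ for both volume forms. Both flows have bounded geometry, so their Green functions bound $\varphi_t$ from above and from below. The two supremum norms on $H^0(H^r)$ are therefore uniformly equivalent. By bounded geometry again, so are the two $L^2$-norms.
\end{proof}

\begin{proposition}\label{Prop:slice}
The set $Z^+$ is locally closed and analytic, and $Z^0$ is closed and analytic in it. The closure of an orbit of $Z^+$ contains exactly one cscK orbit. The resulting map $p:Z^+\to S:=Z^0/\Gamma$ is continuous, and $S$ is Hausdorff.

For $z\in Z^0$ there are an affine $\Gamma_z$-variety $V$ with a fixed point $0$ and a neighbourhood $O$ of $p(z)$ such that
\[
p^{-1}(O)\cong\Gamma\times_{\Gamma_z}V^+,\qquad p^{-1}(O)\cap Z^0\cong\Gamma\times_{\Gamma_z}V^0 .
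\]
Here $V^0$ is a neighbourhood of $0$ in the fixed locus of $\Gamma_z^0$, and $V^+$ is the set of points whose orbit closure meets $V^0$.
\end{proposition}

We call such an $O$ a \emph{chart}.

\begin{proof}
Let $z_1$ and $z_2$ be normalised points in the closure of one orbit. Lemma \ref{Lemma:flow} gives normalised points arbitrarily close to $Uz_1$ and $Uz_2$ which lie in the same $\Gamma$-orbit. By \eqref{Eq:normalised} they lie in the same $U$-orbit, so $Uz_1=Uz_2$. This defines $p$.

Now let $z\in Z^0$ be normalised. Since $\Gamma_z$ is reductive, the slice theorem of Alper, Hall and Rydh \cite{AHR} gives $V$ and an equivariant \'etale map $\epsilon:\Gamma\times_{\Gamma_z}V\to Z$ with $\epsilon[1,0]=z$. It is injective on the orbit of $[1,0]$. Hence it maps a compact $U$-invariant neighbourhood $\widetilde{\m N}$ of $U[1,0]$ homeomorphically onto a neighbourhood $\m N$ of $Uz$. For $e$ close to $U[1,0]$, apply Lemma \ref{Lemma:flow} to $\epsilon(e)$. By uniqueness of path lifting, $\gamma(t)e$ stays in $\widetilde{\m N}$. So there is a saturated neighbourhood $V'$ of $0$ such that every orbit closure in $\Gamma\times_{\Gamma_z}V'$ contains a point of $\widetilde{\m N}$ with normalised image.

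Let $V^0$ be the fixed locus of $\Gamma_z^0$ in $V'$. Its points have closed orbits, so they are cscK. The map $\epsilon$ preserves the dimension of stabilisers, and the points of $V'$ with a stabiliser of dimension $d$ are those of $V^0$. Using the uniqueness proved above, we see that the preimages of $Z^0$ and $Z^+$ in $V'$ are $V^0$ and $V^+$. Both are analytic.

We show that $\epsilon$ is injective on $\Gamma\times_{\Gamma_z}V^0$. Suppose that $\epsilon(e)=\epsilon(e')$. We may assume that $e\in\widetilde{\m N}$ has normalised image, and we can write $e'=\gamma e''$ with $e''$ of the same kind. The group $\Gamma^0_{\epsilon(e'')}$ fixes $e''$, so \eqref{Eq:normalised} gives $e'\in Ue''\subseteq\widetilde{\m N}$. Thus $e=e'$.

Next let $e_1,e_2\in\Gamma\times_{\Gamma_z}V^+$ have the same image. By what we have proved, their orbit closures contain the same closed orbit $\m O$. Lift the paths of Lemma \ref{Lemma:flow} near a normalised point of $\epsilon(\m O)$. We obtain sequences $\gamma_{1,j},\gamma_{2,j}$ such that $\gamma_{1,j}e_1$ and $\gamma_{2,j}e_2$ converge to points of $\m O$, and $\gamma_{2,j}\gamma_{1,j}^{-1}$ converges in $\Gamma$. Then $\gamma_{1,j}e_2$ also converges to a point of $\m O$. As $\epsilon$ is injective on $\m O$, the sequences $\gamma_{1,j}e_1$ and $\gamma_{1,j}e_2$ have the same limit. Since $\epsilon$ is locally injective, $e_1=e_2$.

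This proves the local description, in which $p$ is the quotient map onto $O=V^0/\Gamma_z$. Finally, for two distinct points of $S$ we can choose the sets $\m N$ to be disjoint. The corresponding charts are then disjoint by \eqref{Eq:normalised}.
\end{proof}

\subsection{Fibrations}\label{Subsec:fibrations}
A submersion $Y$ determines vector bundles $\m E_r=\pi_{Y*}H^r$. Their projective frames for $r\in I$ form a holomorphic principal $\Gamma$-bundle $Q$, with an equivariant holomorphic map $y:Q\to Z$. The submersion is admissible when $y$ takes values in $Z^+$, and then $p\circ y$ descends to $f_Y:B\to S$. Conversely, a pair $(Q,y)$ comes from a submersion as soon as the factors of $Q$ lift to vector bundles. The obstruction comes from cohomology with finite coefficients, so it is constant under deformation. A \emph{family} of admissible submersions over $T$ is a pair $(Q,y)$ over $B\times T$ which is an admissible submersion over each $B\times\{t\}$.

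Since $|I|=2m+3$, there are unique rational numbers $a_r$, for $r\in I$, with the following property. For each polynomial $F$ of degree at most $2m+2$, the sum $\sum a_rF(r)\chi_r^{-2}$ is the coefficient of $r$ in the expansion of $F(r)\chi_r^{-2}$ at infinity. Define an invariant bilinear form on $\f s=\bigoplus\f{sl}(\chi_r)$ by
\[
q(\xi,\eta)=\sum_{r\in I}\frac{a_r}{\chi_r}\tr(\xi_r\eta_r).
\]
Given a metric on $Q$, we also write $q$ for the associated Hermitian form on $(0,1)$-forms with values in $\ad Q$. Degrees are normalised so that $\deg\m E=\int_B\tr i\Lambda F$.

\begin{definition}\label{Def:stability}
Let $\m F$ be a collection of increasing $\bb R$-filtrations of the bundles $\m E_r$, for $r\in I$, by saturated subsheaves, each with mean weight zero. Let $B^\circ\subseteq B$ be the open set on which they are filtrations by subbundles. A \emph{splitting} at $b\in B^\circ$ is an element $u\in(\ad Q)_b$ which acts as $w$ on a complement of $\m F_{<w}$ in $\m F_{\leq w}$, for each $w$.

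We call $\m F$ a \emph{filtration of $Y$} if, at each $b\in B^\circ$, the point $e^{tu}y$ converges in $Z^+$ as $t\to\infty$. This does not depend on the splitting. It is a \emph{product} if it is split by an element of $\Lie\Aut(\pi_Y)$. Its degree is
\[
\deg\m F=\sum_{r\in I}a_rD_r,\qquad D_r=\frac1{\chi_r}\sum_w w\deg\gr_w\m E_r .
\]
The submersion $Y$ is \emph{polystable} if $\deg\m F\geq0$ for all its filtrations, with equality only for products.
\end{definition}

Let $h$ be a metric on $Q$, with mean curvature $K_Q=i\Lambda F$, and let $u$ be the Hermitian splitting of $\m F$. Then $u$ is bounded and of class $W^{1,2}$, and $\delbar_Qu$ has negative weights for $\ad u$. The Chern-Weil formula for subsheaves \cite[\S\S3,\,5]{Sim} gives
\begin{equation}\label{Eq:ChernWeil}
\deg\m F=\int_Bq(K_Q,u)+\int_Bq\big(|\ad u|^{-1}\delbar_Qu,\delbar_Qu\big).
\end{equation}

We compare our definition with that of \cite{DS2}. A \emph{fibration degeneration} $(\m Y,\m H)$ is the closure of $\bb C^*\cdot Y$ in the projectivisation of a $\bb C^*$-degeneration of some $\m E_k$. With $n=\dim B$, the Donaldson-Futaki invariant of $(\m Y,jL+\m H)$ has an expansion $j^n\mathrm W_0+j^{n-1}\mathrm W_1+\cdots$. Polystability in the sense of Dervan and Sektnan requires that $\mathrm W_1\geq0$ whenever $\mathrm W_0=0$, with equality only if $\m Y$ normalises to a product outside codimension two in $B$.

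\begin{lemma}\label{Lemma:DS}
An admissible submersion which is polystable in the sense of Dervan and Sektnan is polystable.
\end{lemma}

\begin{proof}
Suppose first that $\m F$ has rational weights; we may scale them to be integers. The Rees construction gives a $\bb C^*$-equivariant family over $B^\circ\times\bb C$ with fibres in $Z^+$. It induces filtrations of all the $\m E_r$ with $r\geq r_0$, which agree with the given ones up to a shift. Define $D_r$ for all these $r$ after subtracting the mean weight $\bar w_r$. By Grothendieck-Riemann-Roch on a complete intersection curve in $B^\circ$, the function $\chi_r^2D_r$ is a polynomial of degree at most $2m+2$. So $\deg\m F$ is the coefficient of $r$ in $D_r$.

The Rees sheaf of $\m E_k$, for $k$ large, defines a fibration degeneration which extends this family. The two leading terms in $j$ of $\chi(B,\gr_w\m E_r\otimes L^{jr})$ depend only on the rank and the degree, which can be computed on $B^\circ$. Hence the mean weight on the sections of $r(jL+\m H)$ over the central fibre, divided by $r$, is
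\[
\frac{\bar w_r}{r}+\frac{c}{j}\,\frac{D_r}{r^2}+O(j^{-2}),\qquad c>0 .
\]
The Donaldson-Futaki invariant is the coefficient of $r^{-1}$, multiplied by a positive factor of order $j^n$. Thus $\mathrm W_0$ is a multiple of a Futaki invariant of a manifold in $Z^+$. Such a manifold has metrics of arbitrarily small Calabi energy, so $\mathrm W_0=0$ \cite{Don05}. It follows that $\mathrm W_1$ is a positive multiple of $\deg\m F$. If it vanishes, then $\m F$ is split by a vertical holomorphic vector field outside codimension two, and this field extends by Hartogs' theorem.

For real weights, let $\f t$ be the smallest rational subspace containing the vector of weights. A small change of this vector inside $\f t$ preserves the signs of any finite set of integral linear forms. As $Z$ embeds equivariantly in a projective space, it preserves the flags and the limits of $e^{tu}y$. The degree is linear on $\f t$, so $\deg\m F\geq0$ by the rational case. If $\deg\m F=0$, then the degree vanishes on $\f t$, and a nearby rational filtration is a product. Its eigenspace decomposition, with the original weights, splits $\m F$ and annihilates $y$.
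\end{proof}

\subsection{Optimal symplectic connections}\label{Subsec:OSC}
Let $X$ be admissible with cscK fibres. It has a smooth relatively cscK metric $\omega$ \cite[Lemma 3.8]{DS1}, which we normalise to be the curvature $iF$ of a metric on $H$. Let $\rho$ be the induced curvature of $-K_{X/B}$ and let $\Delta=-\Lambda_\omega i\partial\delbar$ be the fibrewise Laplacian. Then
\[
\Theta(\omega)=\Delta(\Lambda_{\omega_B}\omega_{\m H})+\Lambda_{\omega_B}\rho_{\m H},
\]
where the subscript denotes the horizontal part. The form $\omega_{\m H}$ differs from the symplectic curvature used in \cite{DS1,Or1} by a form on $B$, which does not affect $\Theta$.

The Lie algebras of the groups $\Aut(X_b,H_b)$ form a holomorphic subbundle $\f g_X\subseteq\ad Q$, whose centre is flat with finite monodromy. Let $h_\omega$ be the $L^2$-metric on $Q$. An element $\xi\in\f g_{X,b}$ is Hermitian for $h_\omega$ when $i\xi$ is a Killing field. Its potential $\ell_\xi$ is the logarithmic derivative of the pull-back of the metric on $H$ by $e^{t\xi/2}$, normalised so that the fibre average $\av(\ell_\xi)$ vanishes. The corresponding function for $-K_{X/B}$ is $\Delta\ell_\xi$.

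After absorbing a positive constant into $\lambda$, equation \eqref{Eq:OSCintro} reads
\begin{equation}\label{Eq:OSC}
\av\big(\ell_\xi\Theta(\omega)\big)+\lambda\langle\xi v_b,v_b\rangle=0\qquad\text{for all $b\in B$ and all Hermitian $\xi\in\f g_{X,b}$.}
\end{equation}
The relative sign is the one for which the linearisation is a sum of two non-negative operators, as in \cite{Or1}. Holomorphic vector fields act trivially on $H^{0,1}(X_b)$ and $H^{0,2}(X_b)$. So it does not matter whether $v_b$ is viewed as a deformation of $(X_b,H_b)$ or as an element of $H^1(X_b,TX_b)$.

The following formula extends McCarthy's computation \cite{McC} for isotrivial fibrations.

\begin{proposition}\label{Prop:Theta}
\begin{enumerate}
\item On a cscK manifold, $q(\xi,\eta)=\av(\ell_\xi\Delta\ell_\eta)$ for Hermitian $\xi$ and $\eta$. In particular $q$ is positive definite on these elements.
\item There is a central Hermitian section $\tau$ of $\f g_X$, independent of $\omega$, such that
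\[
\tfrac12\av\big(\ell_\xi\Theta(\omega)\big)=q\big(K_Q(h_\omega)+\tau,\xi\big).
\]
It satisfies $\int_Bq(\tau,\xi)=0$ for every parallel central section $\xi$, and it vanishes if $X$ is locally trivial over $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
The equivariant Riemann-Roch theorem computes the Chern character of $\m E_r$ as the fibre integral of
\begin{equation}\label{Eq:RR}
e^{r(\omega+\ell_\xi)}\Big(1+\tfrac12(\rho+\Delta\ell_\xi)+\cdots\Big).
\end{equation}
Apply it to one fibre. Since the scalar curvature is constant, the mean weight of $\xi$ is $O(r^{-1})$, and the variance of the weights is $r^2\av(\ell_\xi^2)+r\av(\ell_\xi\Delta\ell_\xi)+O(1)$. The variance is $\chi_r^{-2}$ times a polynomial of degree at most $2m+2$, so (i) follows from the choice of the $a_r$.

For (ii), let $\tau_\omega(\xi)=\frac12\av(\ell_\xi\Theta(\omega))-q(K_Q(h_\omega),\xi)$. By Proposition \ref{Prop:slice}, over a small open subset of $B$ a fixed group $G=\Gamma_z^0$ acts holomorphically on $X$. The isometry groups of the fibres are a smooth family of maximal compact subgroups of $G$. So there is a relatively cscK metric $\omega'$ invariant under a fixed maximal compact subgroup. By Theorem \ref{Thm:known}(i), up to a function on $B$, the metric on $H$ for any $\omega$ is the fibrewise pull-back of that for $\omega'$ by a smooth $G$-valued function $g$. The functional $\tau_{\omega'}$ is $G$-invariant, so it is the pairing with a central element $\tau$.

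We claim that $\tau_\omega=\tau_{\omega'}$. Fix $b\in B$. We can multiply $g$ by a holomorphic function on the right and by a unitary one on the left, so we may assume that $g=e^{s/2}$, where $s$ is Hermitian and vanishes to second order at $b$. Put $\eta=-\Lambda_{\omega_B}i\partial\delbar s$ at $b$. Along $X_b$ the two horizontal distributions agree, while $\Lambda_{\omega_B}\omega_{\m H}$, $\Lambda_{\omega_B}\rho_{\m H}$ and $K_Q$ change by $\ell_\eta$, $\Delta\ell_\eta$ and $\eta$ respectively. Thus $\Theta$ changes by $2\Delta\ell_\eta$, and the claim follows from (i). If $X$ is locally trivial we can take $\omega'$ to be a product, which gives $\tau=0$.

Finally, a parallel central Hermitian section $\xi$ is a global vector field, and $i\xi$ preserves $\omega$. The part of \eqref{Eq:RR} which is linear in $\xi$ and of degree two on $B$ gives
\[
D_r=r^2\int_B\av(\ell_\xi\Lambda_{\omega_B}\omega_{\m H})+\frac r2\int_B\av\big(\ell_\xi\Lambda_{\omega_B}\rho_{\m H}+\Delta\ell_\xi\,\Lambda_{\omega_B}\omega_{\m H}\big)+O(1)
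\]
for the product filtration of $\xi$. Here the term containing the scalar curvature has cancelled against the second coefficient of $\chi_r$. So $\frac12\int_B\av(\ell_\xi\Theta)=\sum a_rD_r$, which equals $\int_Bq(K_Q,\xi)$ by \eqref{Eq:ChernWeil}.
\end{proof}

\section{Construction of the moduli space}\label{Sec:construction}

We first attach a vortex equation to each admissible submersion and show that it is solvable exactly in the polystable case. We then describe the solutions near a given one, and glue the resulting local quotients. The last subsection returns to equation \eqref{Eq:OSC}.

\subsection{Reduction of the structure group}\label{Subsec:reduction}
By Proposition \ref{Prop:slice}, the conjugacy class of $\Gamma_z^0$ is locally constant on $S$. As $B$ is connected, we may replace $S$ by an open and closed subset on which it is the class of a fixed self-adjoint subgroup $G\subseteq\Gamma$. Let $N$ be the normaliser of $G$, which is reductive. By Proposition \ref{Prop:Theta}(i), $q$ is non-degenerate on $\f g$. So there is an $N$-invariant $q$-orthogonal decomposition
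\[
\f s=\f g\oplus\f c\oplus\f m,\qquad \f n=\f g\oplus\f c ,
\]
where $\f c$ is the $G$-fixed part of $\f g^\perp$ and $\f m$ is the sum of its other isotypic components. Choose an invariant form $q_{\f c}$ on $\f c=\f n/\f g$ so large that $(\cdot,\cdot):=q+q_{\f c}$ is positive definite on the Hermitian elements of $\f n$.

\begin{definition}
An \emph{atlas} consists of finitely many charts $O_i$, a smooth partition of unity $\theta_i$ on $B$, closed equivariant embeddings $\iota_i$ of the affine varieties $\Gamma\times_{\Gamma_{z_i}}V_i$ in representations $R_i$ of $\Gamma$, and an $(N\cap U)$-invariant Hermitian product on $R=\bigoplus R_i$. It \emph{applies} to $Y$ if $f_Y(\operatorname{supp}\theta_i)\subseteq O_i$ for all $i$.
\end{definition}

Some atlas applies to any given $Y$. The condition depends only on $f_Y$ and is open in families. Note that $\iota_i$ maps each fibre of $p$ homeomorphically onto a closed subset of $R_i$.

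Choose the base points $z_i$ with $\Gamma_{z_i}^0=G$. Then there are equivariant holomorphic maps
\[
\kappa_i:p^{-1}(O_i)\to\Gamma/\Gamma_{z_i}\to\Gamma/N .
\]
They agree on $Z^0$, where they send $z$ to the conjugate $\Gamma_z^0$ of $G$. Embed $\Gamma/N$ as a closed orbit in a representation, and let $\varpi$ be an equivariant holomorphic retraction onto it from an invariant neighbourhood. Define
\[
\kappa_b(z)=\varpi\Big(\sum_i\theta_i(b)\kappa_i(z)\Big),
\]
for those $z$ such that $p(z)\in O_i$ whenever $b\in\operatorname{supp}\theta_i$. The orbit closure of $z$ meets $Z^0$, so the orbit closure of the sum meets $\Gamma/N$, and hence the sum lies in the domain of $\varpi$. The map $\kappa_b$ is equivariant and holomorphic in $z$, and smooth in $b$. Let $o\in\Gamma/N$ be the base point.

\begin{lemma}\label{Lemma:fibre}
Suppose that $\kappa_b(z)=o$. Then the closure of $Gz$ meets $Z^0$. If $u\in\f s$ is Hermitian and $e^{tu}z$ converges in $Z^+$ as $t\to\infty$, then $u\in\f g$.
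\end{lemma}

\begin{proof}
Since $\kappa_b$ is an equivariant map to $\Gamma/N$, the closure of $Nz$ contains a point $z_0\in Z^0$ with $\kappa_b(z_0)=o$. Then $\Gamma_{z_0}^0=G$, and the orbit $N\iota_i(z_0)$ is closed. Apply Luna's slice theorem for $N$ at this orbit. It shows that some point of $Nz$ has $z_0$ in the closure of its $G$-orbit, and that the stabiliser of this point in $N$ lies in $\Gamma_{z_0}$. As $G$ is normal in $N$, this proves the first claim, and also that every element of $\f n$ fixing $z$ lies in $\f g$.

If $e^{tu}z$ converges, so does $e^{tu}o$. In the symmetric space $\Gamma/U$, the geodesic $e^{-tu}U$ then starts on the totally geodesic orbit of $N$ and stays at bounded distance from it. The distance is convex, so the geodesic lies in the orbit and $u\in\f n$. The limit of $e^{tu}z$ lies in $\kappa_b^{-1}(o)$ and is fixed by $u$. Hence $u\in\f g$.
\end{proof}

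Let the atlas apply to $Y=(Q,y)$. The points of $Q$ at which $\kappa_b\circ y=o$ form a smooth principal $N$-bundle $P$. Decomposing the holomorphic structure of $Q$ along $\f s=\f n\oplus\f m$ gives
\[
\delbar_Q=\delbar_A+\alpha ,
\]
where $A$ is a $(0,1)$-connection on $P$ and $\alpha$ is an $\f m$-valued $(0,1)$-form. Under $\f m=T_o(\Gamma/N)$, the form $\alpha$ is the $\delbar$-derivative of the section $\kappa_b(y)$. Since $y$ is holomorphic, only the dependence of $\kappa_b$ on $b$ contributes:
\begin{equation}\label{Eq:alpha}
\alpha=(\delbar_b\kappa_b)(y).
\end{equation}
Thus, at each $b$, the form $\alpha$ is an $N$-equivariant holomorphic function of the value of $y$. Let $\phi=(\theta_i\,\iota_i\circ y)_i$, which is a smooth section of $P\times_NR$, and put
\[
x(Y)=(P,A,\phi).
\]
We regard $(A,\phi)$ as a point of an affine space of H\"older sections, on which the complex gauge group of $P$ acts.

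\begin{lemma}\label{Lemma:functor}
\begin{enumerate}
\item The isomorphisms $Y\to Y'$ correspond bijectively to the isomorphisms $x(Y)\to x(Y')$.
\item Let $\{Y_t\}$ be a family over a germ $(T,0)$, equivariant under a compact group which fixes $0$. The bundles $P_t$ can be identified with $P_0$ so that $t\mapsto x(Y_t)$ is holomorphic and equivariant. If its derivative along a Zariski tangent vector is tangent to the gauge orbit, then the corresponding first-order deformation of $Y_0$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction is functorial. Conversely, $\phi$ determines $y$, because some $\theta_i$ is positive at each point. Then $y$ determines $\alpha$ by \eqref{Eq:alpha}, and $A$ and $\alpha$ determine $\delbar_Q$. This proves (i). As the $\iota_i$ are immersions, the same argument works to first order and gives the last claim of (ii).

Locally on $B$ there are isomorphisms $P_0\to P_t$ which are holomorphic in $t$ and equal to the identity at $t=0$, because $\kappa_b$ is holomorphic. Embed $N$ as a closed orbit in a representation of $N\times N$. Average the local isomorphisms with a partition of unity on $B$, then over the compact group, and apply an equivariant retraction onto $N$. For small $t$ this gives the required identification.
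\end{proof}

\subsection{Existence of solutions}\label{Subsec:existence}
Consider any triple $x=(P,A,\phi)$; we do not assume that $A$ is integrable or that $\phi$ is holomorphic. A metric $h$ on $P$ determines a Chern connection, with mean curvature $K_A=i\Lambda F$. Define a Hermitian section $\mu(x)$ of $\ad P$ by
\[
(\mu(x),u)=(K_A,u)+\langle u\phi,\phi\rangle .
\]
The \emph{vortex equation} is $\mu(x)=0$. Replacing $h$ by $hg^*g$ is equivalent to replacing $x$ by $gx$, and we call $x$ \emph{solvable} if its orbit contains a zero of $\mu$. The infinitesimal action is $D_x\xi=(-\delbar_A\xi,\xi\phi)$. The K\"ahler identities hold for every unitary connection, and for Hermitian $u$ they give the moment map identity
\begin{equation}\label{Eq:moment}
\int_B(d_x\mu(\dot x),u)=2\operatorname{Re}\langle\dot x,D_xu\rangle_{L^2}.
\end{equation}
The derivative of $K_A$ in the direction $D_xu$ is $\nabla^*\nabla u$. Integrating along $e^{tu}x$, and using Kato's inequality for the second line, we obtain
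\begin{gather}
\|e^ux-x\|_{L^2}^2\leq\int_0^1\|D_{e^{tu}x}u\|^2_{L^2}\,dt=\frac12\int_B\big(\mu(e^ux)-\mu(x),u\big),\label{Eq:basic}\\
|u|\,d^*d|u|\leq\big(\mu(e^ux)-\mu(x),u\big).\label{Eq:pointwise}
\end{gather}

Suppose that $x$ and $gx$ are zeros of $\mu$, and write $g=ke^u$ with $k$ unitary. Then \eqref{Eq:basic} gives $D_xu=0$. So the zeros in an orbit are unique up to unitary gauge, and the stabiliser of a zero is the complexification of its compact unitary stabiliser.

\begin{definition}
A \emph{weak filtration} of $(x,h)$ is a bounded Hermitian section $u$ of $\ad P$ of class $W^{1,2}$ such that, almost everywhere, $\delbar_Au$ has negative weights and $\phi$ has non-positive weights for $u$. We put
\[
E(u)=\int_B(K_A,u)+\int_B\big\langle|\ad u|^{-1}\delbar_Au,\delbar_Au\big\rangle .
\]
We say that $u$ is \emph{split} if there is a $\xi\in\ker D_x$ such that $\xi-u$ has negative weights.
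\end{definition}

Since $\delbar_Au$ lies in the image of $\ad u$, the eigenvalues of a weak filtration in any representation are constant. The next result is well known for holomorphic pairs \cite{Ban,Mun,LT}. We include the proof because our connections are not integrable.

\begin{proposition}\label{Prop:existence}
Suppose that, for every metric, each weak filtration $u$ of $x$ has $E(u)\geq0$ and is split when $E(u)=0$. Then $x$ is solvable.
\end{proposition}

\begin{proof}
\emph{Step 1: compactness.} Let $s_j$ be Hermitian sections such that $s_j$ and $\mu(e^{s_j}x)$ are uniformly bounded. We show that a subsequence is bounded in $W^{2,p}$ for all $p$. By \eqref{Eq:basic} the $s_j$ are bounded in $W^{1,2}$, so we may assume that they converge in $L^2$. By \eqref{Eq:pointwise}, the pointwise distance $\delta_{jl}$ between the metrics $he^{2s_j}$ and $he^{2s_l}$ satisfies $d^*d\delta_{jl}\leq C$. The mean value inequality on small balls then shows that the convergence is uniform. In a faithful representation, $H_j=e^{2s_j}$ satisfies $|\nabla^*\nabla H_j|\leq C(1+|\nabla H_j|^2)$. Choose a smooth $H'$ uniformly close to the limit. The interpolation inequality
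\[
\|\nabla(H_j-H')\|_{L^{2p}}^2\leq C\|H_j-H'\|_{C^0}\|H_j-H'\|_{W^{2,p}}
\]
allows us to absorb the quadratic term in the elliptic estimate, which gives the bound.

\emph{Step 2: the perturbed equation.} We solve
\begin{equation}\label{Eq:perturbed}
\mu(e^sx)+\varepsilon s=0,\qquad0<\varepsilon\leq1 .
\end{equation}
After replacing $x$ by $e^{\mu(x)}x$, there is a solution for $\varepsilon=1$. At a solution, write a variation in terms of $\eta=\frac{\sinh\ad s}{\ad s}\dot s$, the Hermitian part of $(e^s)^{\cdot}e^{-s}$. By the unitary equivariance of $\mu$, the linearised operator is
\[
\eta\longmapsto d\mu(D_{e^sx}\eta)+\varepsilon\,(\ad s)\coth(\ad s)\,\eta .
\]
It is elliptic, self-adjoint and positive by \eqref{Eq:moment}, hence invertible. By \eqref{Eq:pointwise}, a solution satisfies $d^*d|s|+\varepsilon|s|\leq|\mu(x)|$. Therefore
\[
\varepsilon\sup|s|\leq\sup|\mu(x)|,\qquad\sup|s|\leq C(1+\|s\|_{L^2}).
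\]
Step 1 and the continuity method give solutions $s_\varepsilon$ for all $\varepsilon\in(0,1]$. If they are bounded in $L^2$ along a sequence $\varepsilon\to0$, then Step 1 gives a zero of $\mu$.

\emph{Step 3: the unbounded case.} Otherwise $l_\varepsilon=\|s_\varepsilon\|_{L^2}\to\infty$, and the sections $u_\varepsilon=s_\varepsilon/l_\varepsilon$ are uniformly bounded. For a bounded Hermitian section $u$ of class $W^{1,2}$, put
\[
E_T(u)=\int_B(K_A,u)+\int_B\langle ue^{2Tu}\phi,\phi\rangle+2\int_0^T\|e^{t\ad u}\delbar_Au\|_{L^2}^2\,dt .
\]
This is non-decreasing in $T$, and it equals $\int_B(\mu(e^{Tu}x),u)$ when $u$ is smooth. By \eqref{Eq:perturbed}, $E_T(u_\varepsilon)\leq0$ for $T\leq l_\varepsilon$. Taking $T=1$ bounds $u_\varepsilon$ in $W^{1,2}$. A weak limit $u$ has $\|u\|_{L^2}=1$, and $E_T(u)\leq0$ for all $T$ by lower semicontinuity. Letting $T\to\infty$ shows that $u$ is a weak filtration with $E(u)\leq0$.

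By hypothesis, $E(u)=0$ and $u$ is split by some $\xi$. In particular $u$ is smooth, being the Hermitian splitting of the filtration defined by $\xi$. Since $\delbar_A\xi=0$, the number $\int_B(K_A,\xi)$ does not depend on the metric. Computing it with $he^{2tu}$ and letting $t\to\infty$ gives $E(u)=0$, because $e^{tu}A$ converges and $e^{t\ad u}\xi\to u$. Computing it with $he^{2s_\varepsilon}$ gives $-\varepsilon\int_B(s_\varepsilon,\xi)$, because $\xi\phi=0$. Hence $\int_B(u,\xi)=0$. But $(u,\xi)=|u|^2$ pointwise, a contradiction.
\end{proof}

\begin{theorem}\label{Thm:HK}
For any atlas which applies to $Y$, the triple $x(Y)$ is solvable if and only if $Y$ is polystable. In this case $\Aut(\pi_Y)$ is reductive.
\end{theorem}

\begin{proof}
Fix a metric on $P$. We claim that the weak filtrations $u$ of $x(Y)$ are exactly the Hermitian splittings of the filtrations $\m F$ of $Y$, that they take values in $\f g$, and that
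\begin{equation}\label{Eq:degree}
E(u)=\deg\m F .
\end{equation}

At a point of $B$, the vector $\phi$ has non-positive weights if and only if $e^{tu}y$ converges in $Z^+$, because $\iota_i$ is closed on the fibres of $p$. In that case $u\in\f g$ by Lemma \ref{Lemma:fibre}. Moreover $e^{t\ad u}\alpha$ converges by \eqref{Eq:alpha}, so $\alpha$ has non-positive weights. Consider the decomposition
\[
\delbar_Qu=\delbar_Au+[\alpha,u]
\]
along $\f g\oplus\f m$. The last term has negative weights, so $\delbar_Qu$ has negative weights if and only if $\delbar_Au$ does. This shows that the splitting of a filtration of $Y$ is a weak filtration. Conversely, the spectral projections of a weak filtration are weakly holomorphic subbundles of the $\m E_r$. By the regularity theorem of Uhlenbeck and Yau \cite{UY} they come from saturated subsheaves. The section $u$ is continuous on $B^\circ$, so the condition on $\phi$ holds at every point of $B^\circ$.

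The terms of $K_Q-K_A$ which are linear in $\alpha$ take values in $\f m$. So for Hermitian $u\in\f n$,
\begin{equation}\label{Eq:Gauss}
q(K_Q,u)=q(K_A,u)+q([u,\alpha],\alpha).
\end{equation}
If $\alpha=\sum_{w\leq0}\alpha_w$ is the weight decomposition, the last term is $\sum w\,q(\alpha_w,\alpha_w)$. The contribution of $[\alpha,u]$ to the second integrand of \eqref{Eq:ChernWeil} is $\sum|w|\,q(\alpha_w,\alpha_w)$. These two terms cancel, and $q_{\f c}$ vanishes on $\f g$. This proves \eqref{Eq:degree}.

By Lemma \ref{Lemma:functor}, $u$ is split exactly when $\m F$ is a product. So if $Y$ is polystable, then $x(Y)$ is solvable by Proposition \ref{Prop:existence}. Conversely, if the metric solves the vortex equation, then
\[
E(u)=-\int_B\langle u\phi,\phi\rangle+\int_B\big\langle|\ad u|^{-1}\delbar_Au,\delbar_Au\big\rangle\geq0,
\]
with equality only if $D_xu=0$. Finally, $\Aut(\pi_Y)$ is the stabiliser of a zero of $\mu$, so it is reductive.
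\end{proof}

\subsection{Deformations of a solution}\label{Subsec:local}
Let $x_0$ be a zero of $\mu$, and put $\Sigma=\ker D_{x_0}^*$. The operator $D_{x_0}^*D_{x_0}$ is elliptic, so
\begin{equation}\label{Eq:slice}
(\ker D_{x_0})^\perp\times\Sigma\ni(\xi,\sigma)\longmapsto e^\xi(x_0+\sigma)
\end{equation}
is a local biholomorphism at the origin. Let $\sK$ be a compact group acting by unitary gauge transformations which fix $x_0$, and suppose that the Lie algebra of $\sG=\sK^{\bb C}$ maps isomorphically onto $\ker D_{x_0}$. Then $\sG$ acts linearly on $\Sigma$.

The Kempf-Ness functional is defined by $\m K_x(ke^u)=2\int_0^1\!\int_B(\mu(e^{tu}x),u)\,dt$. It is convex along the paths $e^{tu}$, and satisfies $\m K_x(g'g)=\m K_x(g)+\m K_{gx}(g')$ \cite{Don85,Mun}. By \eqref{Eq:moment}, we have $\int_B(\mu(x_0+\sigma),\xi)=\langle\xi\sigma,\sigma\rangle_{L^2}$ for Hermitian $\xi\in\Lie\sG$. Therefore
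\begin{equation}\label{Eq:KN}
\|g\sigma\|_{L^2}^2=\|\sigma\|_{L^2}^2+\m K_{x_0+\sigma}(g),\qquad g\in\sG .
\end{equation}

\begin{proposition}\label{Prop:local}
Let $\bb W$ be a finite-dimensional representation of $\sG$, and let $W\ni0$ be an invariant analytic subset of a saturated neighbourhood of $0$. Let $\sigma:(\bb W,0)\to(\Sigma,0)$ be a $\sK$-equivariant holomorphic germ. Let $\psi_0$ be a smooth $\sK$-invariant function near $0$ which is constant along the orbits in $W$. Assume that $\|d\sigma\|^2+i\partial\delbar\psi_0$ is positive definite on $T_0W$. Then the following hold, after shrinking the saturated neighbourhood.
\begin{enumerate}
\item There is a $\sK$-invariant set $W^{\min}\subseteq W$ of points with closed orbit, containing $0$, such that $W^{\min}/\sK\to W\git\sG$ is a homeomorphism. There are Hermitian sections $s(w)$, smooth in $w$ and with $s(0)=0$, such that $e^{s(w)}(x_0+\sigma(w))$ is a zero of $\mu$ for $w\in W^{\min}$.
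\item For $w$ near $0$, put $\psi(w)=\|\sigma(w)\|_{L^2}^2+\inf_g\m K_{x_0+\sigma(w)}(g)$. Then $\psi+\psi_0$ descends to a continuous strictly plurisubharmonic function on $W\git\sG$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $x_w=x_0+\sigma(w)$. The function $|e^{t\xi}w|^2$ is convex in $t$ for Hermitian $\xi$, so $\sigma(gw)=g\sigma(w)$ whenever $w$ and $gw$ lie in a small ball. By the implicit function theorem there is a unique small Hermitian $s(w)\perp\Lie\sG$ such that $\mu_w:=\mu(e^{s(w)}x_w)$ lies in $\Lie\sG$. By \eqref{Eq:moment}, $d_{x_0}\mu$ vanishes on $\Sigma$, so $\mu(x_w)$ and $s(w)$ are $O(|w|^2)$. Hence the $\sK$-invariant function
\[
\varrho(w)=\|\sigma(w)\|_{L^2}^2+\m K_{x_w}(e^{s(w)})+\psi_0(w)
\]
equals $\|d\sigma(w)\|^2+\psi_0(w)+O(|w|^3)$.

By \eqref{Eq:KN}, for $w\in W$ and $g\in\sG$ near the identity,
\[
\varrho(gw)=\|\sigma(w)\|_{L^2}^2+\m K_{x_w}(e^{s(gw)}g)+\psi_0(w).
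\]
The derivative along a Hermitian $\xi\in\Lie\sG$ is therefore $2\int_B(\mu_w,\xi)+O(|w|)\|\mu_w\|\|\xi\|$. Taking $\xi=\mu_w$, we see that $\mu_w=0$ at every small $w\in W$ at which $\varrho$ is critical along the orbit.

We modify $\varrho$ without changing these points. Subtract the pluriharmonic part of the quadratic Taylor polynomial of $\psi_0$, which is the real part of a $\sG$-invariant polynomial. Then add a large $\sK$-invariant sum $\sum|g_j|^2$, where the $g_j$ are holomorphic, vanish on $W$, and have differentials which cut out $T_0W$. Now $\varrho$ is a positive definite Hermitian form up to an error $O(|w|^3)$. Cutting off the error outside a small ball, we obtain a smooth $\sK$-invariant strictly plurisubharmonic exhaustion of $\bb W$.

For such a function, consider the set of points which are critical along their orbit. By \cite{HHL}, it meets exactly the closed orbits, its quotient by $\sK$ is homeomorphic to $\bb W\git\sG$, and the restriction of $\varrho$ to it descends to a continuous plurisubharmonic function. Intersecting this set with $W$ proves (i). Let $p_j$ be generators of the ring of invariants which vanish at $0$. The same argument applied to $\varrho-\varepsilon\sum|p_j|^2$ shows that the descended function is strictly plurisubharmonic.

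It remains to identify it. For $w\in W^{\min}$, the functional $\m K_{x_w}$ is minimised at $e^{s(w)}$ by convexity, so $\psi+\psi_0$ agrees there with the original $\varrho$. By \eqref{Eq:KN}, $\psi$ is constant along orbits near $0$. For an arbitrary small $w$, choose a Hermitian $\xi\in\Lie\sG$ such that $e^{t\xi}w$ converges to a point $w'$ with closed orbit, and choose $g'$ with $\mu(g'x_{w'})=0$. Put $g_t=g'e^{t\xi}$. Then $\mu(g_tx_w)$ decays exponentially. For any fixed $g$, convexity gives
\[
\m K_{x_w}(g)\geq\m K_{x_w}(g_t)-O(t)\,\|\mu(g_tx_w)\|_{L^2}.
\]
So $\inf\m K_{x_w}=\lim\m K_{x_w}(g_t)$, and \eqref{Eq:KN} gives $\psi(w)=\psi(w')$.
\end{proof}

\subsection{The moduli space of polystable submersions}\label{Subsec:moduli}
We use the following compactness property. Suppose that $x_j\to x$ and $x_j'\to x'$, and that $k_j$ are unitary isomorphisms with $\|k_jx_j-x_j'\|_{L^2}\to0$. Then the $k_j$ are bounded in $W^{1,2}$, and a weak limit is a unitary isomorphism from $x$ to $x'$. If $k_jx_j=x_j'$, a subsequence converges in the H\"older topology.

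\begin{lemma}\label{Lemma:unique}
An analytically semistable submersion $Y$ has only one polystable degeneration, up to isomorphism.
\end{lemma}

\begin{proof}
Let $Y_1$ and $Y_2$ be two of them. They have the same moduli map as $Y$, so we can use one atlas. Each degeneration is given by a filtration of $Y$ by subbundles. If $u_i$ is its Hermitian splitting, then $e^{tu_i}x(Y)$ converges exponentially fast to $x(Y_i)$. By Theorem \ref{Thm:HK} we can choose $g_i$ with $\mu(g_ix(Y_i))=0$. Put $x_i(t)=g_ie^{tu_i}x(Y)$. Then $\mu(x_i(t))$ decays exponentially, and $x_2(t)=k_te^{s_t}x_1(t)$ with $k_t$ unitary and $s_t=O(t)$. By \eqref{Eq:basic}, $\|x_2(t)-k_tx_1(t)\|_{L^2}\to0$. So $x(Y_1)\cong x(Y_2)$, and $Y_1\cong Y_2$ by Lemma \ref{Lemma:functor}.
\end{proof}

We write $[Y]$ for the isomorphism class of this degeneration, and $\m M$ for the set of such classes.

\begin{proof}[Proof of Theorem \ref{Thm:moduli}]
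\emph{The versal family.} Let $Y$ be polystable, so that $\sG=\Aut(\pi_Y)$ is reductive. The stack of maps from $B$ to $[Z/\Gamma]$ is algebraic and locally of finite type, with affine diagonal \cite{HR}. By \cite[Theorem 1.1]{AHR} there are an affine $\sG$-scheme $W'$ with a fixed point $0$ and an \'etale map from $[W'/\sG]$ to this stack, sending $0$ to $Y$. This gives a $\sG$-equivariant family $\{Y_w\}$ which is versal at every point, and $T_0W'$ is the space of first-order deformations of $Y$. Versality holds for analytic families too, as they are locally induced from Hilbert schemes.

The set $Z^+$ is closed and analytic in an invariant open subset of $Z$, and $B$ is compact. So the admissible members form an invariant analytic subset $W_Y$ of a saturated neighbourhood of $0$. Embed $W'$ in a representation $\bb W$ of $\sG$.

\emph{The local moduli space.} Choose an atlas, and a metric for which $x_0=x(Y)$ is a zero of $\mu$. By Lemma \ref{Lemma:functor} and \eqref{Eq:slice}, $x(Y_w)$ is gauge equivalent to $x_0+\sigma(w)$, where $\sigma$ is a $\sK$-equivariant holomorphic germ with values in $\Sigma$ and $d\sigma$ is injective on $T_0W_Y$. Extend $\sigma$ to $\bb W$, average over $\sK$, and apply Proposition \ref{Prop:local} with $\psi_0=0$.

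By Theorem \ref{Thm:HK}, $Y_w$ is polystable when the orbit of $w$ is closed. Every $w\in W_Y$ is carried to a closed orbit by a one-parameter subgroup. So every $Y_w$ is analytically semistable, and $w\mapsto[Y_w]$ factors through a map
\[
c_Y:W_Y\git\sG\to\m M .
\]
If $Y_w$ is polystable, it is isomorphic to the member over the closed orbit in $\overline{\sG w}$, by Lemma \ref{Lemma:unique}. The two stabilisers in $\sG$ then have the same dimension, so the orbit of $w$ is closed.

We claim that $c_Y$ is injective near the origin. Let $w_j,w_j'\to0$ in $W_Y^{\min}$ satisfy $Y_{w_j}\cong Y_{w_j'}$. The corresponding zeros of $\mu$ differ by unitary gauge transformations, and a subsequence of these converges to an element of $\sK$. After moving $w_j$ by this element, there are gauge transformations $g_j\to1$ with $g_j(x_0+\sigma(w_j))=x_0+\sigma(w_j')$. Write $g_j=e^{\xi_j}g_j'$, with $\xi_j\perp\Lie\sG$ small and $g_j'\in\sG$ close to the identity. The injectivity of \eqref{Eq:slice} gives $\sigma(g_j'w_j)=\sigma(w_j')$. Since $\sigma$ embeds $W_Y$ near $0$, we get $g_j'w_j=w_j'$. This proves the claim, and we shrink $W_Y$ so that $c_Y$ is injective.

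\emph{Gluing.} Let $\{Y_t'\}$ be a family of admissible submersions over $T$, and suppose that $Y'_{t_0}$ is analytically semistable with $[Y'_{t_0}]$ in the image of $c_Y$. Versality, applied to the polystable degeneration of $Y'_{t_0}$, shows that $Y'_{t_0}\cong Y_w$ for some $w\in W_Y$. By versality at $w$, the family is induced near $t_0$ by a holomorphic map to $W_Y$. So the nearby members are analytically semistable, and $t\mapsto c_Y^{-1}[Y_t']$ is defined and holomorphic near $t_0$.

Apply this to the versal family of another polystable submersion $Y'$. The preimage of the image of $c_Y$ is a saturated open subset of $W_{Y'}$, and the resulting holomorphic map to $W_Y\git\sG$ is invariant. So $c_Y^{-1}\circ c_{Y'}$ is a holomorphic map defined on an open set. The maps $c_Y$ therefore make $\m M$ a complex space satisfying (i) and (ii). It has a countable topology, because every submersion occurs in one of countably many Hilbert schemes.

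\emph{The Hausdorff property.} Let $Y$ and $Y'$ be polystable and suppose that they cannot be separated. Then there are $w_j\to0$ in $W_Y^{\min}$ and $w_j'\to0$ in $W_{Y'}^{\min}$ with $Y_{w_j}\cong Y'_{w_j'}$. Since $S$ is Hausdorff, $f_Y=f_{Y'}$, so we can use the same atlas for both; the maps $c_Y$ and $c_{Y'}$ do not depend on it. The corresponding zeros of $\mu$ are unitarily isomorphic and converge to $x(Y)$ and $x(Y')$. By the compactness property $x(Y)\cong x(Y')$, and so $Y\cong Y'$.
\end{proof}

\subsection{Submersions with an optimal symplectic connection}

\begin{proof}[Proof of Theorem \ref{Thm:OSC}]
We begin with (ii). Choose an atlas which applies to $X$, and write $R=R^G\oplus R'$ as a representation of $N$. By Lemma \ref{Lemma:functor}, $x(Y_s)=(P,A_s,\phi_s^G+\phi_s')$ is holomorphic in $s$. We have $\phi_0'=0$, because the fibres of $X$ are cscK. Hence
\[
x_s=(P,A_s,\phi_s^G+s^{-1}\phi_s')
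\]
extends holomorphically to $s=0$, with value $x_0=(P,A_0,\phi_0+\dot\phi')$. For $s\neq0$, the triple $x_s$ is $x(Y_s)$ for a rescaled Hermitian product on $R$, so Theorem \ref{Thm:HK} applies to it.

We compare $\dot\phi'$ with $v$. At a point of $P$, the derivative $\dot y$ lies in $\ker d\kappa_b\subseteq T_zZ$, where $z\in Z^0$ and $\Gamma_z^0=G$. This kernel meets the tangent space of the orbit in $\f c\cdot z$, which is fixed by $G$. The kernel of $T_zZ/\f s\cdot z\to H^1(X_b,TX_b)$ is a quotient of $H^{0,1}(X_b)$, and is also fixed by $G$. So $\dot\phi'$ and the non-invariant part of $v_b$ are the images of the non-invariant part of $\dot y$ under equivariant injections. In particular they have the same non-zero weights for any element of $\f g$, and $\ker D_{x_0}=\f a(X,v)$.

We claim that $x_0$ is solvable. A weak filtration $u$ of $x_0$, for any metric, is also one of $x(X)$. So it splits a filtration $\m F$ of $X$, and $E(u)=\deg\m F$. Let $\omega$ solve \eqref{Eq:OSC}. The bundle $\f g_X$ is self-adjoint for $h_\omega$, so $h_\omega$ is a metric on $P$. Let $u'$ be the corresponding Hermitian splitting of $\m F$. Then $v$ has non-positive weights for $u'$, as this condition depends only on $\m F$. The central component of $u'$ is holomorphic and Hermitian, hence parallel, so $\int_Bq(\tau,u')=0$. By \eqref{Eq:degree} and Proposition \ref{Prop:Theta},
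\[
\deg\m F=-\frac\lambda2\int_B\langle u'v,v\rangle+\int_B\big\langle|\ad u'|^{-1}\delbar u',\delbar u'\big\rangle\geq0 .
\]
If equality holds, then $u'\in\f a(X,v)$, so $u$ is split. The claim follows from Proposition \ref{Prop:existence}.

Choose the metric so that $\mu(x_0)=0$, and let $\sG$ be the stabiliser of $x_0$. By \eqref{Eq:slice}, $x_s$ is gauge equivalent to $x_0+\sigma_s$, where $\sigma_s\in\Sigma$ is holomorphic in $s$ and $\sigma_0=0$. The gauge transformation is smooth by elliptic regularity. Since $\sG$ acts fibrewise on a bundle of finite rank, only finitely many irreducible representations occur in $\Sigma$. In each multiplicity space, take a basis of the $\m O_{\bb C,0}$-module generated by the components of $\sigma_s$. Whenever a non-trivial constant combination of the basis vanishes at $0$, replace one of the elements involved by this combination divided by $s$. This lowers the vanishing order of the wedge product, so the process stops. We obtain a finite-dimensional representation $\bb W'$, a holomorphic family of equivariant injections $j_s:\bb W'\to\Sigma$, and a holomorphic curve $e_s\in\bb W'$ with $\sigma_s=j_s(e_s)$.

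Apply Proposition \ref{Prop:local} to $W=\bb C\oplus\bb W'$, with $\sigma(s,e)=j_s(e)$ and $\psi_0=|s|^2$. For small $s\neq0$, some one-parameter subgroup $\zeta$ of $\sG$ carries $x_0+\sigma_s$ to a solvable limit. Undoing the rescaling, we obtain triples $\zeta(t)x(Y_s)$ which extend holomorphically to $t=0$. As $\iota_i$ is closed on the fibres of $p$, the limiting section $\phi$ determines a map $y$ into $Z^+$, and then a form $\alpha$ by \eqref{Eq:alpha}. By continuity, $\delbar_A+\alpha$ is integrable and $y$ is holomorphic. So we have a $\bb C^*$-equivariant family of admissible submersions. Its central member is polystable by Theorem \ref{Thm:HK}, and thus $Y_s$ is analytically semistable.

The derivative of \eqref{Eq:slice} is injective at $(0,\sigma_s)$, so $\ker D_{x_0+\sigma_s}\subseteq\Lie\sG=\f a(X,v)$. If $\dim\Aut(\pi_{Y_s})\geq\dim\f a(X,v)$, the two spaces are equal. Then the orbit of $e_s$ is finite, hence closed, and $Y_s$ is polystable. This proves (ii).

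For (i), suppose first that $X$ has an optimal symplectic connection. The claim above, for the constant family, shows that $x(X)$ is solvable. So $X$ is polystable. Conversely, let $h$ solve the vortex equation for $x(X)$. Since $\f g$ annihilates $\phi$, the $\f g$-component of $K_A(h)$ vanishes. Choose a relatively cscK metric $\omega$ and write $h=h_\omega e^{s+s'}$, with $s$ and $s'$ taking values in the commuting ideals $\f g$ and $\f c$. The $\f g$-component of the curvature does not depend on $s'$. Moreover $h_\omega e^s=h_{\omega'}$, where $\omega'$ is the relatively cscK metric obtained by pulling back the metric on $H$ fibrewise by $e^{s/2}$. Adding a central section $s''$ to $s$ changes the mean curvature by $\frac12d^*ds''$. As $\tau$ is orthogonal to the parallel sections, we can solve $\frac12d^*ds''=-\tau$. The resulting metric satisfies $p_E(\Theta)=0$ by Proposition \ref{Prop:Theta}.

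For (iii), let the fibres degenerate to $M_z$. The fibre of $p$ through $z$ is $\Gamma\times_{\Gamma_z}V_z$, where $V_z$ consists of the points of $V$ with $0$ in their orbit closure. An equivariant map $V\to T_0V$ whose differential is the identity embeds $V_z$ as a closed subvariety \cite{Lun}. So $Y$ is given by a holomorphic principal $\Gamma_z$-bundle $P'$ and a holomorphic section $v$ of $P'\times_{\Gamma_z}T_0V$ with values in $V_z$. Put $X=P'\times_{\Gamma_z}M_z$. The proof of Theorem \ref{Thm:HK} applies to the triple $(P',\delbar,v)$, with $\Gamma_z$ in place of $N$, with the form $q$, and with $\alpha=0$. Metrics on $P'$ correspond to relatively cscK metrics on $X$. By Proposition \ref{Prop:Theta} with $\tau=0$, the vortex equation for $\lambda/2$ times the $L^2$-product is \eqref{Eq:OSC}.
\end{proof}

Corollary \ref{Cor:DS} follows from Lemma \ref{Lemma:DS} and Theorem \ref{Thm:OSC}(i).

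\begin{remark}\label{Rmk:example}
The condition on dimensions in Theorem \ref{Thm:OSC}(ii) cannot be dropped. Let $B$ be a curve of genus at least two, let $L_0$ be a non-trivial line bundle of degree zero, and let $\m E$ be a non-split extension of $L_0$ by $\m O_B$. The bundle $\m E$ is simple, so $Y=\bb P(\m E)$ has finite relative automorphism group. It degenerates to $X=\bb P(\m O_B\oplus L_0)$ with $v=0$, and \eqref{Eq:OSCintro} has a solution. Here $\f a(X,v)$ has dimension one. Every Hausdorff moduli space which receives continuous maps from families must identify $Y$ with $X$, although they are not isomorphic.
\end{remark}

\section{Weil-Petersson type K\"ahler metrics}\label{Sec:WP}

A K\"ahler metric on a complex space is given by continuous strictly plurisubharmonic local potentials which differ by real parts of holomorphic functions. We write $\equiv$ for equality modulo such real parts. We construct potentials on the base of any family, compatibly with pull-back up to $\equiv$. If they descend to the spaces $W_Y\git\sG$, they are compatible on $\m M$. Indeed, near a point $[Y]$ we can compare them on $W_Y$, and average the holomorphic function over $\sK$ so that it descends.

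The first potential comes from the moduli of the fibres. The Weil-Petersson form of cscK manifolds is a K\"ahler form on each space $V^0$, with smooth potential, and it is compatible with changes of chart \cite[\S\S7--8]{FS}, \cite[\S\S2.3,\,4]{DN}. Choose invariant potentials $\psi_i$ on small charts $O_i$ and put
\[
\psi_0(w)=\int_B\sum_i\theta_i\,\psi_i\circ f_{Y_w}.
\]
The moduli map of a family lifts locally to a holomorphic map into $V^0$. So $\psi_0$ is smooth, plurisubharmonic, constant along orbits and well defined up to $\equiv$. Its Levi form is $\int_B|\dot f|^2_{WP}$, where $\dot f$ is the derivative of the lift.

The second potential is the Donaldson functional in families. Consider a principal bundle with reductive structure group and an invariant form $q'$, not necessarily positive. For a $(0,1)$-connection $A$ and a metric $h_0$, put
\[
\m D_A(h_0,h_0e^{2u})=2\int_0^1\!\!\int_Bq'\big(K_A(h_0e^{2tu}),u\big)\,dt .
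\]
Given a holomorphic family $A_w=A_0+\beta_w$, define a function of the metric $h$ by
\begin{equation}\label{Eq:Donaldson}
\m D_w(h)=\int_Bq'(\beta_w,\beta_w)_{h_0}+\m D_{A_w}(h_0,h).
\end{equation}
By the Bott-Chern formula \cite{Don85}, for a smooth family of metrics $h_w$ the form $i\partial\delbar\,\m D_w(h_w)$ is a fixed multiple of the fibre integral of $q'(F\wedge F)\wedge\omega_B^{n-1}$. Consequently a change of $h_0$, or a gauge transformation holomorphic in $w$, changes $\m D_w$ only by the real part of a holomorphic function of $w$. When the parameter space is singular, we first extend the data to an ambient ball, which is allowed because integrability is not needed.

We apply this to $\widehat Q=Q\times_B(P/G)$. Its structure group is $\Gamma\times N/G$, and we use the form $q\oplus q_{\f c}$.

\begin{lemma}\label{Lemma:canonical}
The bundle $P/G$, with the connection induced by $A$, is holomorphic and canonically independent of the atlas.
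\end{lemma}

\begin{proof}
Let $\kappa$ and $\kappa'$ be two maps as in \S\ref{Subsec:reduction}. Join them by the path $\varpi((1-t)\kappa+t\kappa')$, and lift it using the invariant connection on $\Gamma\to\Gamma/N$ defined by $\f m$. This gives an isomorphism $P\to P'$. It is an equivariant function of the value of $y$, holomorphic in $y$ and smooth in $b$, and it is the identity when $y\in Z^0$.

Consider the $\f c$-component of the difference of the two connections and, for three choices, the image in $N/G$ of the composite $P\to P'\to P''\to P$. Both are continuous $G$-invariant functions of $y\in\kappa_b^{-1}(o)$, and both are trivial on $Z^0$. By Lemma \ref{Lemma:fibre} they are trivial everywhere. Locally on $B$ we can take $\kappa'=\kappa_i$, for which $P'$ is holomorphic.
\end{proof}

Let $\m D_w$ be the functional \eqref{Eq:Donaldson} of $\widehat Q$. Given an atlas, define
\[
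\Psi(w)=\inf_h\Big\{\m D_w(h)-\int_Bq(\alpha_w,\alpha_w)_h+\int_B|\phi_w|^2_h\Big\},
\]
where $h$ runs over the metrics on $P_w$.

\begin{lemma}\label{Lemma:Psi}
The functions $\Psi$ define a K\"ahler metric on the open subset of $\m M$ to which the atlas applies. For two atlases, the difference $\Psi-\Psi'$, computed with the same $\m D_w$, is a well-defined continuous function on the intersection of their open subsets.
\end{lemma}

\begin{proof}
On $W_Y$, use the trivialisation in which $x(Y_w)=x_0+\sigma(w)$, and let $h_0$ be the metric for which $\mu(x_0)=0$. The form $q\oplus q_{\f c}$ restricts to $(\cdot,\cdot)$ on the diagonal copy of $\f n$. The decomposition $\beta_w=(A_w-A_0)+(\alpha_w-\alpha_0)$ is orthogonal, so
\[
\int_B(q\oplus q_{\f c})(\beta_w,\beta_w)_{h_0}\equiv\|A_w-A_0\|_{L^2}^2+\int_Bq(\alpha_w,\alpha_w)_{h_0}.
\]
Integrating \eqref{Eq:Gauss} gives
\[
\m D_{A_w+\alpha_w}(h_0,h)=\m D_{A_w}(h_0,h)+\int_Bq(\alpha_w,\alpha_w)_h-\int_Bq(\alpha_w,\alpha_w)_{h_0}.
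\]
Thus the terms containing $\alpha$ cancel in $\Psi$. Since $\m K_x(g)=\m D_A(h_0,h_0g^*g)+\|g\phi\|^2-\|\phi\|^2$ and $\|\phi_w\|^2\equiv\|\phi_w-\phi_0\|^2$, we obtain $\Psi\equiv\psi$, where $\psi$ is the function of Proposition \ref{Prop:local}. This proves the first claim. By Lemma \ref{Lemma:canonical}, the same $\m D_w$ can be used for both atlases. For fixed $w$ it is determined by $Y_w$ up to an additive constant, which cancels in $\Psi-\Psi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:WP}]
Whether an atlas applies to $Y$ depends only on $f_Y$, so (ii) follows from Lemma \ref{Lemma:Psi}.

We prove (i). As $Z^0$ is closed and analytic in $Z^+$, the members of $W_Y$ with cscK fibres form a closed invariant analytic subset $W_Y^0$. Their quotients define $\m M^0$. For $[X]\in\m M^0$ the bundle $P$ is holomorphic and does not involve an atlas. The form $q$ is rational, so $\f c$ is the Lie algebra of a connected algebraic normal subgroup $C\subseteq N$. The bundle $\bar P=P/C$ has adjoint bundle $\f g_X$, and a solution of the vortex equation induces a metric on it with zero mean curvature. Let $\bar{\m D}_w$ be the functional \eqref{Eq:Donaldson} of $\bar P$ for the form $q$. We define the \emph{Weil-Petersson metric} of $\m M^0$ by the potentials
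\[
\psi_0(w)+\inf_h\bar{\m D}_w(h).
\]

To see that they are strictly plurisubharmonic, apply Proposition \ref{Prop:local} to $W_X^0$, with structure group $N/C$ and $R=0$. We must check the positivity assumption. Suppose that the Levi form of $\psi_0$ vanishes on a tangent vector. Then the local lifts to $V^0$ are constant to first order, so the deformation of $X$ is locally trivial over $B$. It is therefore given by a class in $H^1(B,\f g_X)$. This is also the class of the induced deformation of $\bar P$, and its harmonic representative is the image of the vector under $d\sigma$. If that vanishes too, then the deformation is trivial and the vector is zero. This proves (i).

For (iii), we glue the metrics of Lemma \ref{Lemma:Psi} by Richberg's device of taking a maximum. Let $\m C\subseteq\m M$ be compact. The union of the images of the maps $f_Y$, for $[Y]\in\m C$, is compact in $S$. Using invariant functions on the spaces $V^0$ and cut-off functions, choose a map $e:S\to\bb R^l$ which is injective on this set and smooth on each $V^0$. For $[Y]\in\m C$ define
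\[
\delta_Y(Y')=\int_B|e\circ f_{Y'}-e\circ f_Y|^2 .
\]
This function is continuous, and on $\m C$ it vanishes only where $f_{Y'}=f_Y$. Comparing Levi forms on the spaces $V^0$ and integrating over $B$ shows that $k\psi_0-\delta_Y$ is plurisubharmonic near $\m C$ for $k\gg0$.

Choose an atlas which applies to $Y$. After multiplying $\delta_Y$ by a constant, the atlas applies on all of $\m C\cap\{\delta_Y\leq3\}$. Finitely many of the sets $\{\delta_Y<1\}$ cover $\m C$; denote the corresponding functions by $\delta_a$ and $\Psi_a$. By Lemma \ref{Lemma:Psi} there is a constant $C_0$ with $|\Psi_a-\Psi_{a'}|<C_0$ on $\m C\cap\{\delta_a\leq3,\ \delta_{a'}\leq3\}$. On the interior of $\m C$, consider the local potentials
\[
k\psi_0+\max\{\Psi_a-C_0\delta_a\ :\ \delta_a<3\}.
\]
An index with $\delta_a\geq2$ never attains the maximum. So, locally and for $k\gg0$, this is the maximum of a fixed finite set of continuous strictly plurisubharmonic functions. A change of the local choices adds the same real part of a holomorphic function to every entry. The potentials therefore define a K\"ahler metric.
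\end{proof}

\end{document}
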